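\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sph}{\mathbb S}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\eu}{g_{\mathrm{eu}}}

\begin{document}
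\title{Scalar-mean rigidity with and without the spin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp scalar curvature comparison theorems obtained from the Dirac operator apply to spin maps, and Gromov has suggested that this restriction can be removed. We show that in general it cannot. There is a K\"ahler metric of positive Ricci curvature on $\sph^2\times\sph^2$ which is rigid for spin maps of nonzero degree, but which receives a distance non-increasing map of degree one from a non-spin manifold of strictly larger scalar curvature. In the other direction, we remove the spin and Euler characteristic assumptions, in all dimensions, from the scalar-mean theorems of Wang and Xie for conformal metrics whose background has constant curvature. We also extend Llarull's theorem, without spin, to all conformally round metrics with positive Schouten tensor.
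\end{abstract}
\maketitle

\section{Introduction}

Lower bounds on scalar curvature have long been studied by two methods, the minimal hypersurfaces of Schoen--Yau \cite{SY} and the twisted Dirac operators of Gromov--Lawson \cite{GL1}. The second has produced many more sharp comparison theorems, at the price of a spin hypothesis. This paper asks whether that hypothesis belongs to the geometry or only to the method.

The prototype is the theorem of Llarull \cite{Ll}: a distance non-increasing map of nonzero degree from a closed spin $n$-manifold with $\Sc\ge n(n-1)$ to the unit sphere is an isometry. Goette and Semmelmann replaced the sphere by manifolds with nonnegative curvature operator and nonzero Euler characteristic \cite{GS2}, and, under an index condition, by K\"ahler manifolds with nonnegative Ricci curvature \cite{GS1}. Lott \cite{Lott} allowed a convex boundary in the first of these theorems.

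We use the following terminology. Manifolds are oriented and $n\ge2$. Mean curvature is the divergence of the outer unit normal, and a boundary is convex if its second fundamental form is nonnegative.

\begin{definition}
Let $(N^n,g_N)$ be compact and connected, possibly with boundary. A \emph{comparison map} is a smooth distance non-increasing map $f\colon(M,\partial M)\to(N,\partial N)$ of nonzero degree, from a compact connected $(M^n,g_M)$, such that
\[
\Sc_{g_M}\ge f^*\Sc_{g_N},\qquad H_{g_M}\ge f^*H_{g_N}.
\]
We call $(N,g_N)$ \emph{fully scalar--mean extremal} if every comparison map satisfies both inequalities with equality, and \emph{fully scalar--mean rigid} if every comparison map is a local isometry. We write \emph{spin} in place of \emph{fully} if this is required only when $w_2(M)=f^*w_2(N)$. For closed $N$ we omit the words ``scalar--mean''.
\end{definition}

Wang and Xie \cite{WX} extended Lott's theorem to conformal metrics. They proved that $\psi^{-2}g$ is spin scalar--mean extremal on a spin manifold $N$ if $\chi(N)\ne0$, $g$ has nonnegative curvature operator and convex boundary, and $\psi>0$ has nonnegative Hessian. They left open whether there is a proof without spinors.

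After listing the theorems of Llarull and Goette--Semmelmann, the K\"ahler one included, Gromov wrote \cite[Section 4]{Gr1}:
\begin{quote}
\emph{Probably, ``spin'' can be removed all together in these theorems.}
\end{quote}
Recent work supports this. Following results in dimension four \cite{CWXZ,WWZ}, Wang, Wang, Xie and Zhu \cite{WWXZ} removed the spin condition in all dimensions for round spheres and strictly convex Euclidean domains. Hyperbolic balls were treated by Lu \cite{Lu} for $n\le5$ and by Jiang and Wang \cite{JW} in general.

Our first theorem shows that the expectation is nevertheless false.

\begin{theorem}\label{thm:counter}
There is a K\"ahler metric $g_N$ of positive Ricci curvature on $N=\sph^2\times\sph^2$ which is spin rigid but not fully extremal. More precisely, for some $a,b\ge0$ the manifold $M=N\#a\CP^2\#b\overline{\CP}{}^2$ has a metric $g_M$ for which the collapsing map $f\colon M\to N$ is distance non-increasing and
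\[
\Sc_{g_M}\ge\tfrac{11}{10}\,f^*\Sc_{g_N}>0 .
\]
\end{theorem}

A Ricci-flat K3 surface is not such an example. Its connected sum with its mirror image and enough copies of $\sph^2\times\sph^2$ is spin and has positive scalar curvature, so it is not spin extremal. The closest precedent known to us is LeBrun's counterexample to the generalized positive action conjecture \cite{LeB}.

In the other direction, we answer the question of Wang and Xie for backgrounds of constant curvature. The convex function is arbitrary, and nothing is assumed about the dimension or the Euler characteristic.

\begin{theorem}\label{thm:extremal}
Let $(N^n,g)$ be compact and connected, and let $\widetilde g=\psi^{-2}g$ with $\psi$ smooth and positive. If
\begin{enumerate}
\item $g$ has constant nonnegative sectional curvature,
\item $\partial N$ is empty or convex in $g$, and
\item $\psi$ has nonnegative Hessian in $g$,
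\end{enumerate}
then $(N,\widetilde g)$ is fully scalar--mean extremal.
\end{theorem}

\begin{theorem}\label{thm:rigid}
In Theorem \ref{thm:extremal}, suppose also that the curvature of $g$ is positive or that the Hessian of $\psi$ is positive definite. Then $(N,\widetilde g)$ is fully scalar--mean rigid.
\end{theorem}

\begin{theorem}\label{thm:sphere}
Let $\widetilde g$ be a smooth metric on $\sph^n=\R^n\cup\{\infty\}$ which equals $\psi^{-2}\eu$ on $\R^n$, where $D^2\psi>0$. Then $(\sph^n,\widetilde g)$ is fully rigid.
\end{theorem}

These three theorems follow from a dimension descent by $\mu$-bubbles \cite{SY,Gr2}. The prescribed mean curvatures are the components of one $\R^n$-valued function, which takes the place of the potential in the Dirac operator of \cite{WX}. The use of the trace norm in such a descent comes from \cite{WWZ}. Singular sets in high dimensions have been handled by conformal blow-up in \cite{BHHSZ,BW,BZ,WWXZ}. We borrow the idea of an ambient function that blows up on the singular set from Brendle--Wang \cite{BW}, and that of shielding from Lesourd--Unger--Yau \cite{LUY}. Here both the boundary and the singular set are absorbed into the vector-valued function. As a result, no capillary hypersurfaces are needed, and only the Hausdorff dimension of the singular set is used.

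Section \ref{sec:counter} contains the proof of Theorem \ref{thm:counter} and is independent of the other proofs. Section \ref{sec:descent} carries out the descent. We deduce extremality in Section \ref{sec:extremal} and rigidity in Section \ref{sec:rigid}. Section \ref{sec:examples} gives examples and states what remains open.

\section{A spin rigid metric that is not fully extremal}\label{sec:counter}

In this section $N=\CP^1\times\CP^1$. The first assertion of Theorem \ref{thm:counter} is a case of \cite{GS1}, whose argument we recall.

\begin{lemma}\label{lem:spin}
Every K\"ahler metric of positive Ricci curvature on $N$ is spin rigid.
\end{lemma}

\begin{proof}
Let $f\colon M\to N$ be a comparison map with $M$ spin. Then $\widehat A(M)=0$ because $\Sc_{g_M}>0$. The Dirac operator twisted by $f^*K_N^{-1/2}=f^*\mathcal O(1,1)$ therefore has index $\deg f\neq0$. Write the Ricci form at a point as $r_1e^1\wedge e^2+r_2e^3\wedge e^4$ with $r_i>0$. The twisting term in the Lichnerowicz formula has norm at most
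\[
\tfrac12\big(r_1|f^*(e^1\wedge e^2)|+r_2|f^*(e^3\wedge e^4)|\big)\le\tfrac12(r_1+r_2)=\tfrac14f^*\Sc_{g_N}.
\]
So a harmonic spinor is parallel, and both pulled-back forms have norm one everywhere. As $\|df\|\le1$, the map $df$ is an isometry.
\end{proof}

Fix a smooth curve $D=\{s=0\}$ of bidegree $(4,4)$. It has genus $9$ and self-intersection $32$. We will concentrate the Ricci curvature of $N$ along $D$, where it produces a cone angle $\pi$. We then build a competitor with the sharper angle $2\pi/3$ out of quartics in $\CP^2$. The gain comes from the fact that $c_1(\CP^2)$ is divisible by $3$, while $c_1(N)$ is divisible only by $2$.

Identify a neighborhood of $D$ with a neighborhood of the zero section of its normal bundle. This bundle will carry a Hermitian metric $|v|$ and a unitary connection, and we put $\rho=|v|^{1/2}$. For a rotationally symmetric metric $\gamma$ on $\mathbb C$ and $\mu>0$, let $\gamma^\mu$ be $\mu$ times the pullback of $\gamma$ under $v\mapsto v/\mu$. If $k$ is a metric and $\mu$ a positive function on $D$, then $k\oplus\gamma^\mu$ denotes the orthogonal sum of $k$ on the horizontal spaces and $\gamma^\mu$ on the fibers. Set
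\[
\gamma_N=\frac{|dv|^2}{\sqrt{|v|^2+1}},\qquad
\gamma_N^0=4d\rho^2+\rho^2d\theta^2,\qquad
\gamma_M^0=9d\rho^2+\rho^2d\theta^2 .
\]
The last two are the cones of angles $\pi$ and $2\pi/3$, and $\gamma_N^\mu\to\gamma_N^0$ as $\mu\to0$.

\begin{proposition}\label{prop:target}
There are K\"ahler metrics $g_\delta$ on $N$ with $\Ric>0$, defined for small $\delta>0$, together with a metric $g_0$ on $N\setminus D$, a metric $g_D$ and a positive smooth function $m$ on $D$, and a Hermitian metric on the normal bundle, with the following properties.
\begin{enumerate}
\item As $\delta\to0$, $g_\delta\to g_0$ and $\Sc_{g_\delta}\to0$ uniformly on compact subsets of $N\setminus D$.
\item For every $\kappa>1$ there is $\rho_0>0$ such that, for all small $\delta$,
\[
g_\delta\le\kappa\,(g_D\oplus\gamma_N^{m\delta}),\qquad
\Sc_{g_\delta}\le\kappa\,\Sc(\gamma_N^{m\delta})\qquad\text{on }\{\rho\le\rho_0\}.
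\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the limit metric.} The double cover of $N$ branched along $D$ is a K3 surface. By Yau's theorem \cite{Yau}, the pullback of a K\"ahler class of $N$ contains a unique Ricci-flat K\"ahler form. It is invariant under the involution, and so gives a form $\omega_0$ and a metric $g_0$ on $N\setminus D$.

Give $\mathcal O(4,4)$ a Hermitian metric with curvature form $\Theta>0$. Take local coordinates $(z,y)$ on $N$ with $D=\{z=0\}$, so that the cover has coordinates $(\sqrt z,y)$. By \cite{Sch}, a smooth invariant function on the cover is locally of the form $u(z,|z|,y)$ with $u$ smooth. Malgrange division \cite{Mal} of $u(z,t,y)$ by $t^2-|z|^2$, followed by a partition of unity, writes it as $u_0+\lambda|s|$ with $u_0,\lambda\in C^\infty(N)$. Applying this to a K\"ahler potential, we obtain
\begin{equation}\label{eq:omega0}
\omega_0=\alpha+\ddb(\lambda|s|),\qquad \omega_0^2=\Omega/|s|.
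\end{equation}
Here $\alpha$ is a smooth closed $(1,1)$-form on $N$, and $\Omega$ is a smooth volume form with Ricci form $\Theta/2$. Positivity on the cover gives $\lambda|_D>0$ and $\alpha|_D>0$.

\emph{Step 2: approximate solutions.} The volume form $\Omega_\delta=\Omega/\sqrt{|s|^2+\delta^2}$ has Ricci form
\begin{equation}\label{eq:ric}
\frac{\delta^2}{2}\left(\frac{\Theta}{|s|^2+\delta^2}+\frac{i\,\nabla s\wedge\overline{\nabla s}}{(|s|^2+\delta^2)^2}\right)>0 .
\end{equation}
Using the regularization of \cite{CGP}, put
\[
\Psi_\delta(t)=\int_0^t\frac{\sqrt{\tau^2+\delta^2}-\delta}{\tau}\,d\tau,\qquad
\widehat\omega=\alpha+\ddb\big(\lambda\Psi_\delta(|s|)\big).
\]
The function $\Psi_\delta$ is smooth in $t^2$ and satisfies $\Psi_{c\delta}(ct)=c\Psi_\delta(t)$. On compact subsets of $t>0$ we have $\Psi_\delta(t)-t=O(\delta^{3/4})$ with all derivatives. In particular, $\widehat\omega=\omega_0+O(\delta^{3/4})$ away from $D$.

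Fix a point $(z_0,y_0)$ near $D$, and let $r$ be the value of $(|s|^2+\delta^2)^{1/4}$ there. Write $|s|=b|z|$ with $b$ smooth and positive. Substitute $z=r^2z'$, $y=y_0+ry'$ and $\delta=r^2\delta'$. Then
\[
r^{-2}\widehat\omega=r^{-2}\alpha+\ddb\big(\lambda\Psi_{\delta'}(b|z'|)\big).
\]
Regard $r$ and $\delta'$ as independent parameters. On a ball of fixed small radius about the chosen point, $|z'|^2+\delta'^2$ is bounded above and below. Hence the coefficients of $r^{-2}\widehat\omega$ and $r^{-4}\Omega_\delta$ are smooth in $(z',y',r)$ up to $r=0$, uniformly in $\delta'$. At $r=0$ the first becomes
\[
G=\frac{\lambda b^2\, i\,dz'\wedge d\bar z'}{4\sqrt{b^2|z'|^2+\delta'^2}}+\alpha_{y\bar y}\,i\,dy'\wedge d\bar y',
\]
with $\lambda$, $b$ and $\alpha_{y\bar y}$ frozen at $(0,y_0)$. This is the product of a positively curved surface and a plane. Since $r\ge\sqrt\delta$, it follows that $\widehat\omega$ is K\"ahler for small $\delta$, with bisectional curvature at least $-C/\sqrt\delta$. Here and below $C$ is independent of $\delta$.

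Let $F=\log(\Omega_\delta/\widehat\omega^2)$. It vanishes for $\delta'=0$ by \eqref{eq:omega0}. For $r=0$ it is a constant independent of $\delta'$, so it vanishes there too. Thus $F=O(r)$ in the rescaled $C^2$ norm. Moreover $\partial_rF=O(\delta'^{3/4})$, so $|F|\le Cr\delta'^{3/4}=C\sqrt\delta\,(\sqrt\delta/r)^{1/2}$. With dominated convergence, this gives
\begin{equation}\label{eq:F}
|\Delta_{\widehat\omega}F|\le C/\sqrt\delta,\qquad |F|\le C\sqrt\delta,\qquad \|F\|_{L^3(\widehat\omega)}=o(\sqrt\delta).
\end{equation}

\emph{Step 3: exact solutions.} By \cite{Yau} there is a continuous path of K\"ahler forms $\omega_t=\widehat\omega+\ddb\phi_t$, $0\le t\le1$, with $\omega_t^2=e^{tF+c_t}\widehat\omega^2$ and $\phi_t$ of mean zero. The constants $c_t$ are $o(\sqrt\delta)$. We claim that $\omega_t=(1+o(1))\widehat\omega$ uniformly as $\delta\to0$. The path starts at $\widehat\omega$, so it suffices to prove this assuming $\frac12\widehat\omega\le\omega_t\le2\widehat\omega$.

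Under that assumption,
\[
\ddb\phi_t\wedge(\omega_t+\widehat\omega)=(e^{tF+c_t}-1)\widehat\omega^2
\]
is a uniformly elliptic equation in divergence form. The Sobolev and Poincar\'e constants of $\widehat\omega$ are uniform, because $(z(|z|^2+\delta^2)^{-1/4},y)$ are uniformly bi-Lipschitz charts near $D$. Moser iteration and \eqref{eq:F} give $\|\phi_t\|_\infty=o(\sqrt\delta)$.

Let $\lambda_1,\lambda_2$ be the eigenvalues of $\omega_t$ relative to $\widehat\omega$. The Aubin--Yau inequality (see \cite{Yau,CGP}) gives
\[
\Delta_{\omega_t}\log(\lambda_1+\lambda_2)\ge
\frac{t\Delta_{\widehat\omega}F+\big(\frac{\lambda_1}{\lambda_2}+\frac{\lambda_2}{\lambda_1}-2\big)\widehat R_{1\bar12\bar2}}{\lambda_1+\lambda_2}\ge-\frac C{\sqrt\delta},
\]
while $\Delta_{\omega_t}\phi_t=2-\lambda_1^{-1}-\lambda_2^{-1}$. Choose $A=A(\delta)$ with $A\sqrt\delta\to\infty$ and $A\|\phi_t\|_\infty\to0$. At a maximum of $\log(\lambda_1+\lambda_2)-A\phi_t$ we get $\lambda_1^{-1}+\lambda_2^{-1}\le2+o(1)$. As $\lambda_1\lambda_2=1+o(1)$, we have $\lambda_1+\lambda_2\le2+o(1)$ at that point, and hence everywhere. So $\lambda_i=1+o(1)$, as claimed.

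Let $g_\delta$ be the metric at $t=1$. Its Ricci form is \eqref{eq:ric}, and (1) follows. In the rescaled coordinates, \eqref{eq:ric} equals $\Ric_G+O(r\delta'^2)$, whereas $\Sc_G\ge\delta'^2/C$. So $g_\delta$ and its scalar curvature agree with $r^2G$ and its scalar curvature up to factors $1+O(r)+o(1)$. Finally, let $g_D$ be the metric of $\alpha|_D$. Choose $|v|$ so that the first factor of $r^2G$ is $|dv|^2/|v|$ when $\delta=0$, and put $m=|v|/|\nabla_vs|$. Then $r^2G$ agrees with $g_D\oplus\gamma_N^{m\delta}$ up to a factor $1+O(r)$, and its scalar curvature agrees with $\Sc(\gamma_N^{m\delta})$ in the same sense. This proves (2).
\end{proof}

Call a symmetric tensor $e$ on a punctured neighborhood of $D$ \emph{negligible} if $|\nabla^je|=O(\rho^{1-j})$ for $j\le2$, measured in $g_D\oplus\gamma_M^0$.

\begin{proposition}\label{prop:source}
For some $M=N\#a\CP^2\#b\overline{\CP}{}^2$, with the sums taken away from $D$, there is a metric $g_1$ on $M\setminus D$ with $\inf\Sc_{g_1}>0$ which near $D$ equals $k\oplus\gamma_M^0$ plus a negligible tensor, for some metric $k$ on $D$.
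\end{proposition}

\begin{proof}
Regard $\CP^2$ as an orbifold with isotropy $\Z/3$ along a smooth quartic. Its first Chern class is $3-\frac23\cdot4=\frac13$ times the hyperplane class. By the orbifold Calabi--Yau theorem \cite[Section 6.5]{Joy}, it has a K\"ahler metric with $\Ric>0$.

The Gromov--Lawson connected sum \cite{GL2} is equivariant under isometries fixing the center. It can therefore be performed at points of the singular curves, with a gluing reflection that reverses the curve and preserves its normal plane. Join two copies of our orbifold in this way, and then perform three self-sums. We obtain an orbifold metric with $\Sc>0$ on $M_0=2\CP^2\#3(\sph^1\times\sph^3)$. Its singular set is a connected oriented surface $D_0$ of genus $3+3+3=9$ and self-intersection $32$, whose homology class is divisible by $4$.

Let $X_0\subset M_0$ and $X\subset N$ be the complements of tubular neighborhoods of $D_0$ and $D$. By divisibility, there is a homomorphism $\pi_1X_0\to\Z/4$ sending the meridian to $1$. The complement of a smooth connected curve of positive self-intersection in a simply connected projective surface has abelian fundamental group \cite{Nori}. Hence $\pi_1X=\Z/4$, generated by the meridian.

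The boundaries $\partial X_0$ and $\partial X$ are isomorphic principal circle bundles. Under an isomorphism, the two classes in $H^1(\partial X;\Z/4)$ agree on the fiber, so they differ by a class from $H^1(D;\Z/4)$. A gauge transformation $D\to\sph^1$ removes the difference. Fix an isomorphism that matches the two classes.

Surgeries on circles in $X_0$ make $\pi_1X_0\to\Z/4$ an isomorphism. Now take connected sums with copies of $\CP^2$ and $\overline{\CP}{}^2$, at least one, to get a manifold $X_1$ with the same signature as $X_2=X\#\CP^2$. Because of the projective planes, both maps $X_i\to B=BSO\times B(\Z/4)$ are $2$-connected.

Kreck's theorem \cite[Theorem 2]{Kr} states that, for compact connected $4$-manifolds with $2$-connected normal $B$-structures, a compatible diffeomorphism of the boundaries extends to a diffeomorphism after adding copies of $\sph^2\times\sph^2$, provided the glued manifold is $B$-null-bordant. Here the bordism group is $\Omega_4^{SO}(B(\Z/4))\cong\Z$, detected by the signature. So our bundle isomorphism extends to
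\[
X_1\#l_1(\sph^2\times\sph^2)\cong X\#\CP^2\#l_2(\sph^2\times\sph^2)\cong X\#(l_2+1)\CP^2\#l_2\overline{\CP}{}^2 .
\]

The left side was obtained from $X_0$ by interior surgeries of codimension three and by connected sums with manifolds of positive scalar curvature. By \cite{GL2,SY} these preserve $\Sc>0$ and leave the metric near $D_0$ unchanged. Transport this metric to $M\setminus D$, using normal exponential coordinates in which $3\rho$ is the distance to $D_0$. The expansion of a smooth metric in Fermi coordinates, in the orbifold charts, gives the stated form near $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We first compare the normal planes. Put $R=|v|(1+|v|^2)^{-1/4}$. Then $\gamma_N=\sigma_N^{-2}dR^2+R^2d\theta^2$ with $\sigma_N=1-|v|^2/(2+2|v|^2)$. A metric of this form has scalar curvature $-(\sigma^2)'/R$. Define the smooth metric $\gamma_M=\sigma_M^{-2}dR^2+R^2d\theta^2$ on $\mathbb C$ by
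\[
\sigma_M^2=1-\tfrac{10}9(1-\sigma_N^2)-\tfrac1{18}\big(1-(1+R^2)^{-1/4}\big).
\]
Since $\sigma_M^2$ decreases to $1/9$, the relative difference between $\gamma_M$ and $\gamma_M^0$ is $O(|v|^{-1/4})$ at infinity, with scale-invariant derivative bounds. Moreover,
\begin{equation}\label{eq:caps}
\gamma_M\ge\gamma_N,\qquad
\Sc(\gamma_M)=\tfrac{10}9\Sc(\gamma_N)+\tfrac1{36}(1+R^2)^{-5/4}.
\end{equation}

Let $f\colon M\to N$ be a smooth collapsing map, equal to the identity near $D$. Fix $\kappa>1$ with $\frac{10}9\kappa^{-5}\ge\frac{11}{10}$. Choose $\rho_1\le\rho_0$ so small that $f$ is the identity and $g_1\ge\kappa^{-1}(k\oplus\gamma_M^0)$ on $\{\rho\le\rho_1\}$. For large $\Lambda$, let $\Phi$ be a radial diffeomorphism $\rho\mapsto\tau(\rho)$ of $M\setminus D$, with $\tau'\ge1/\Lambda$, $\tau=\rho/\Lambda$ near $0$, and $\tau=\rho$ for $\rho\ge\rho_1$. Set $h=\Lambda^2\Phi^*g_1$, and fix $\Lambda$ so large that $\Lambda^2k\ge g_D$ and $h\ge f^*g_0$ outside $\{\rho<\rho_1\}$. Then
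\[
\inf\Sc_h>0,\qquad h\ge\kappa^{-2}f^*g_0,
\]
and $h=\Lambda^2k\oplus\gamma_M^0+e$ near $D$, with $e$ negligible.

Next we smooth $h$. Let $\zeta$ be a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Near $D$ put
\[
h_\delta=\Lambda^2k\oplus\gamma_M^{m\delta}+\zeta(|v|/\delta)\,e .
\]
On $\{|v|\le2\delta\}$, the metric $\delta^{-1}h_\delta$ is locally within $O(\sqrt\delta)$ in $C^2$ of the product of $\gamma_M^m$ with a plane. Hence $\Sc_{h_\delta}=(1+O(\sqrt\delta))\Sc(\gamma_M^{m\delta})$ there.

Near a point with $|v|\ge2\delta$, rescale by $\rho^{-2}$ and put $\epsilon=(\delta/|v|)^{1/4}$. Let $G$ be the flat product of $\gamma_M^0$ with a plane, and write the rescaled $h$ as $G+A$. Let $G+B$ be the product of the rescaled $\gamma_M^{m\delta}$ with the same plane, with $m$ frozen. In $C^2$ we have $A=O(\rho)$ and $B=O(\epsilon)$, and the rescaled $h_\delta$ is $G+A+B+O(\rho\epsilon)$. Scalar curvature is a smooth function of the $2$-jet and $\Sc_G=0$. So the rescaled $h_\delta$ has scalar curvature
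\[
\Sc_{G+A}+\Sc_{G+B}+O(\rho\epsilon).
\]
The first term is positive, and the second is at least $\epsilon/C$ by \eqref{eq:caps}. Thus $\Sc_{h_\delta}\ge(1-C\rho)\Sc(\gamma_M^{m\delta})$.

By \eqref{eq:caps} and Proposition \ref{prop:target}(2), there is a small $\rho_2>0$ such that, for all small $\delta$,
\begin{equation}\label{eq:final}
h_\delta\ge\kappa^{-3}f^*g_\delta,\qquad \Sc_{h_\delta}\ge\tfrac{10}9\kappa^{-2}f^*\Sc_{g_\delta}
\end{equation}
on $\{\rho\le\rho_2\}$. Extend $h_\delta$ to $M$ by interpolating to $h$ with a fixed cutoff on $\{\rho_2\le\rho\le2\rho_2\}$. Outside $\{\rho<\rho_2\}$ we have $h_\delta\to h$ smoothly, so Proposition \ref{prop:target}(1) gives \eqref{eq:final} there too when $\delta$ is small. The metrics $g_N=g_\delta$ and $g_M=\kappa^3h_\delta$ have the required properties, and $g_N$ is spin rigid by Lemma \ref{lem:spin}.
\end{proof}

\section{Dimension descent with a vector-valued potential}\label{sec:descent}

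Write $|L|_1$ for the trace norm of a linear map. It is the maximum of $\sum\langle Lx_i,y_i\rangle$ over pairs of orthonormal systems. In particular, if $L=(L',\ell)$ takes values in $\R^{m-1}\times\R$ and $\nu$ is a unit vector, then
\begin{equation}\label{eq:split}
|L|_1\ge|\ell(\nu)|+\big|L'|_{\nu^\perp}\big|_1 .
\end{equation}
For a function $\varphi$ and a vector-valued function $q$ on a Riemannian manifold, put
\[
\Sc_\varphi=\Sc+2\Delta\varphi-|d\varphi|^2,\qquad \cE(q)=|q|^2-2|dq|_1 .
\]
The triangle inequality gives
\begin{equation}\label{eq:super}
\cE(q_1+q_2)\ge\cE(q_1)+\cE(q_2)+2\langle q_1,q_2\rangle .
\end{equation}
Fix $n\ge2$. Set $T_n(s,t)=s^2/(n-1)$, and for $0\le m<n$ set
\[
T_m(s,t)=\max\Big\{0,\ \frac{s^2}{n-1}-\frac{t^2}{n-m}\Big\}.
\]
For $s,t\ge0$ these functions are nondecreasing in $s$, and they are Lipschitz where $s$ is bounded. We also fix a smooth function $\theta\colon[0,2)\to[1,\infty)$ equal to $1$ on $[0,1]$ and to $(2-t)^{-2}$ near $2$. It satisfies $|\theta'|\le C\theta^{3/2}$.

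Let $Y^m$ be a Riemannian manifold without boundary, not necessarily complete or connected. A \emph{potential} on $Y$ is a smooth proper map $q\colon Y\to\R^m$ of nonzero degree with $|dq|=o(|q|^2)$ as $|q|\to\infty$.

\begin{theorem}\label{thm:descent}
Let $0\le m\le n$, let $q$ be a potential on $Y^m$, and let $\varphi\in C^\infty(Y)$, with $\varphi=0$ if $m=n$. Then the function
\begin{equation}\label{eq:main}
\Sc_\varphi+\cE(q)+T_m(|q|,|d\varphi|)
\end{equation}
is not everywhere positive.
\end{theorem}

\begin{proof}
For $m=0$, $Y$ is nonempty and \eqref{eq:main} vanishes. Suppose that $m\ge1$ and that \eqref{eq:main} is positive. We construct a counterexample in dimension $m-1$.

\emph{Step 1: localization.} Let $\eta=\varepsilon|q|^2/(1+\varepsilon|q|^2)$. Then $|d(\eta q)|_1\le3\eta|dq|_1$, so
\[
\cE(q+\eta q)\ge\cE(q)+\eta\big(2|q|^2-6|dq|_1\big).
\]
The last term is at least $\eta|q|^2$ outside a fixed compact set, and it is $O(\varepsilon)$ on that set. Replacing $q$ by $q+\eta q$ with $\varepsilon$ small, we may assume that \eqref{eq:main} is also at least $|q|^2/8$ for large $|q|$.

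Write $q=(q',q_m)$, and take a large $K$ such that $\pm2K$ are regular values of $q_m$. Put
\[
Q'=\theta(|q'|/K)\,q',\qquad h=\theta(|q_m|/K)\,q_m,\qquad Q=(Q',h).
\]
The map $Q$ is defined on $Y_0=\{|q'|<2K,\ |q_m|<2K\}$ and equals $q$ where $|q|\le K$. Let $\theta_*$ be the larger of the two values of $\theta$. Where $|q|\ge K$, we have $|Q|\ge K\theta_*$ and $|dQ|_1\le C\theta_*^{3/2}|dq|_1=\theta_*^{3/2}o(K^2)$ as $K\to\infty$. We can therefore fix $K$ and $\sigma>0$ such that
\begin{equation}\label{eq:local}
\Sc_\varphi+\cE(Q)+T_m(|q|,|d\varphi|)\ge\sigma(1+|Q|^2)\qquad\text{on }Y_0 .
\end{equation}
Also $|dQ'|\le C(1+|Q'|^{3/2})$.

\emph{Step 2: the hypersurface.} Let $U=\{|q'|<3K,\ |q_m|<2K\}$ and $E_0=U\cap\{q_m<0\}$. By compactness and lower semicontinuity, the functional
\[
\mathcal A(E)=\int_{U\cap\partial^*E}e^{-\varphi}+\int_{E\triangle E_0}|h|e^{-\varphi}
\]
has a minimizer $E$ among subsets of finite perimeter in $U$.

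We claim that $\partial E\cap\{|q'|\le2K\}$ is a compact subset of $U$. Choose a smooth function $\xi\ge0$ of $|q'|$ which vanishes for $|q'|\le5K/2$ and is positive at $3K$, and put $u=q_m-\xi$. For $c$ near $2K$, the set $\overline U\cap\{u\ge c\}$ misses $\{|q'|=3K\}$, and $du\ne0$ on it. Since $\mathcal A(E)<\infty$, the coarea formula shows that the areas of $E\cap\{q_m=c'\}$ tend to zero along some sequence $c'\to2K$. Apply the divergence theorem to $e^{-\varphi}\nabla u/|\nabla u|$ on $E\cap\{u>c,\ q_m<c'\}$. For almost every $c$ we get
\[
\mathcal A(E\cap\{u\le c\})-\mathcal A(E)\le\int_{E\cap\{u>c\}}(C-h)e^{-\varphi},
\]
with $C$ independent of $c$. So $E\cap\{u>c\}$ is null when $c$ is close to $2K$. The same argument applies to $U\setminus E$ near $q_m=-2K$, and the claim follows.

By the regularity theory for almost minimizing boundaries \cite{Mag,Mor}, $\partial E$ is the disjoint union of a smooth hypersurface $\Sigma$ and a closed set $S$ of Hausdorff dimension at most $m-8$. The set $S$ is empty if $m\le7$. Let $\nu$, $A$ and $H$ be the outer normal, second fundamental form and mean curvature of $\Sigma$. The first variation gives $H-\partial_\nu\varphi=-h$. By stability and \cite{FS}, there is a positive function $e^{-\chi}$ on $\Sigma$ with
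\[
-(\Delta_\Sigma-\nabla^\Sigma\varphi\cdot\nabla^\Sigma)e^{-\chi}\ge
\big(|A|^2+(\Ric+\Hess\varphi)(\nu,\nu)-\partial_\nu h\big)e^{-\chi}.
\]
If $m=1$, then $\Sigma$ is finite and all tangential terms vanish.

\emph{Step 3: the inequality on $\Sigma$.} The Gauss equation gives
\[
\Sc_\varphi=\Sc^\Sigma_\varphi+2(\Ric+\Hess\varphi)(\nu,\nu)+|A|^2-h^2 .
\]
Hence $\varphi_1=\varphi|_\Sigma+\chi$ satisfies
\begin{equation}\label{eq:gauss}
\Sc^\Sigma_{\varphi_1}\ge\Sc_\varphi+h^2-2\partial_\nu h+|A|^2+|d\chi|^2 .
\end{equation}
Let $j=n-m$. By Cauchy--Schwarz,
\[
\frac{h^2}{n-1}\le|A|^2+\frac{(\partial_\nu\varphi)^2}{j},\qquad
\frac{|d\varphi_1|^2}{j+1}\le|d\chi|^2+\frac{|\nabla^\Sigma\varphi|^2}{j},
\]
where the terms with denominator $j$ are absent if $j=0$. Adding these and using $|h|\ge|q_m|$, we see that
\[
W:=|A|^2+|d\chi|^2+T_{m-1}(|q'|,|d\varphi_1|)-T_m(|q|,|d\varphi|)\ge0 .
\]
From now on all derivatives are taken along $\Sigma$. By \eqref{eq:split}, \eqref{eq:local} and \eqref{eq:gauss},
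\begin{equation}\label{eq:slice}
\Sc^\Sigma_{\varphi_1}+\cE(Q')+T_{m-1}(|q'|,|d\varphi_1|)\ge\sigma(1+|Q'|^2)+W
\qquad\text{on }\Sigma\cap Y_0 .
\end{equation}
Since $T_m$ and $d\varphi$ are bounded on $Y_0$, we also have $|d\varphi_1|\le\sqrt W+C$.

\emph{Step 4: removing the singular set.} Choose a small $z\in\R^{m-1}\setminus q'(S)$ which is a regular value of $q'$ both on $Y$ and on $\Sigma$, and put $Z=q'-z$. Then $|Z|\ge c_0>0$ on a neighborhood $O$ of the compact set $S_0=S\cap\{|q'|\le2K\}$.

Embed a neighborhood of $\overline U$ isometrically in a Euclidean space. By Step 2, $\Sigma\cap Y_0$ has bounded mean curvature there. If $S_0\ne\emptyset$, put $a=m-\frac72$, so that $a-4>\dim S_0$. Cover $S_0$ by finitely many open Euclidean balls $B(x_i,r_i)$ with $x_i\in S_0$ and with $\tau=\sum r_i^{a-4}$ as small as we please. The constants $C$ in this step do not depend on the cover. With $d_i=|x-x_i|$, define
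\[
v=1+\sum r_i^{a-4}d_i^{-a},\qquad w=\sum r_i^{a}d_i^{-a},\qquad y=dv/v .
\]
If $S_0=\emptyset$, these sums are empty. We have $w\le v-1$ everywhere and $w>1$ on $S_0$. For small $\tau$ we also have $v<3/2$ outside $O$. On $\widetilde Y=\Sigma\cap Y_0\cap\{w<1\}$ set
\[
\beta=\frac{\sqrt v}{(1-w)^2}-1,\qquad
\widetilde q=Q'-z+\beta Z,\qquad
\widetilde\varphi=\varphi_1-\tfrac12\log v .
\]

The change of weight gives
\begin{equation}\label{eq:weight}
\begin{split}
\Sc^\Sigma_{\widetilde\varphi}-\Sc^\Sigma_{\varphi_1}
&=-\frac{\Delta v}v+\frac34|y|^2+\langle d\varphi_1,y\rangle\\
&\ge-\frac{\Delta v}v+\frac12|y|^2-C|y|-W .
\end{split}
\end{equation}
On $\widetilde Y$ we have $d_i>r_i$, so H\"older's inequality gives
\[
|dw|\le a\sum r_i^{a-1}d_i^{-a}\le a\,w^{3/4}(v-1)^{1/4}.
\]
Therefore $|d\beta|\le\frac12(1+\beta)|y|+J$, where $J\le C(1+\beta)^{3/2}$ everywhere and $J\le C(v-1)$ where $v\le3/2$. As $Z$ and $dZ$ are bounded,
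\[
\cE(\beta Z)\ge-\tfrac12|y|^2-C|y|+\big[\tfrac12\beta^2|Z|^2-C\beta-CJ\big].
\]
Where $v\le3/2$, the bracket is at least $-C(v-1)$. Elsewhere $|Z|\ge c_0$, and it is at least $-C$. Thus
\begin{equation}\label{eq:shield}
\cE(\beta Z)\ge-\tfrac12|y|^2-C|y|-C\,\frac{v-1}v .
\end{equation}

The vector $Q'-q'$ is a nonnegative multiple of $q'$ and vanishes where $|q'|\le K$. Hence $\langle Q'-z,Z\rangle\ge|Z|^2$, and so $|\widetilde q|\ge|Z|$. It follows that
\begin{align*}
\cE(\widetilde q)&\ge\cE(Q')-|z|(1+|Q'|^2)+\cE(\beta Z),\\
T_{m-1}(|\widetilde q|,|d\widetilde\varphi|)&\ge T_{m-1}(|q'|,|d\varphi_1|)-C_0(|z|+|y|),
\end{align*}
where $C_0$ depends only on $K$ and $n$. We may assume that $z$ was chosen with $(1+C_0)|z|\le\sigma/2$. Combining these inequalities with \eqref{eq:slice}--\eqref{eq:shield}, we obtain
\begin{equation}\label{eq:new}
\Sc^\Sigma_{\widetilde\varphi}+\cE(\widetilde q)+T_{m-1}(|\widetilde q|,|d\widetilde\varphi|)
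\ge\frac\sigma2+\frac{-\Delta v-C|dv|-C(v-1)}{v}.
\end{equation}
Since $\dim\Sigma-2-a=\frac12$ and the mean curvature is bounded,
\[
-\Delta d_i^{-a}\ge\tfrac a2\,d_i^{-a-2}-Cd_i^{-a-1}.
\]
The function $\frac a2d^{-a-2}-Cd^{-a-1}-Cd^{-a}$ is bounded below for $d>0$. So the right side of \eqref{eq:new} is at least $\sigma/2-C\tau$. Fix a cover for which this is positive.

\emph{Step 5: $\widetilde q$ is a potential.} We have $|\widetilde q|^2\ge|Q'-z|^2+\beta^2|Z|^2$. Any sequence leaving all compact subsets of $\widetilde Y$ has a subsequence along which $|q'|\to2K$ or $w\to1$. In either case $|\widetilde q|\to\infty$, so $\widetilde q$ is proper. For the fixed cover, $y$ is bounded on $\widetilde Y$. Since $\beta=O(1+|\widetilde q|)$, we get $|d\widetilde q|=O(1+|\widetilde q|^{3/2})$.

The zeros of $\widetilde q$ are the zeros of $Z$ on $\Sigma$. These all lie outside $O$, hence in $\widetilde Y$, and near them $\widetilde q=(1+\beta)Z$. So the degree of $\widetilde q$ is, up to sign, the intersection number of $\Sigma$ with the curve $\{q'=z\}\cap U$. This curve avoids $S$. It lies in $E$ near $q_m=-2K$ and outside $E$ near $q_m=2K$. The intersection number is therefore $\pm\deg q\ne0$.

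Thus $(\widetilde Y,\widetilde\varphi,\widetilde q)$ is a counterexample in dimension $m-1$, and the theorem follows by induction.
\end{proof}

\section{Scalar-mean extremality}\label{sec:extremal}

Let $V$ be a flat Euclidean vector bundle over $(M^n,g)$. For a section $p$ of $V$ and a unit section $\nu$ of $V|_{\partial M}$, put
\begin{align*}
\cS(g,p)&=\Sc_g+n(n-1)|p|^2-2(n-1)|dp|_1,\\
\cB(g,p)&=H_g+(n-1)\langle p,\nu\rangle-|d\nu|_1 .
\end{align*}
Theorem \ref{thm:descent}, with $m=n$ and $q=(n-1)p$, says that $\cS(g,p)$ cannot be everywhere positive if $p$ is a potential. We reduce Theorem \ref{thm:extremal} to this statement by means of the conformal change formulas
\begin{equation}\label{eq:conf}
\begin{split}
e^{-2w}\cS(e^{-2w}g,e^wp)={}&\Sc_g+2(n-1)\Delta w-(n-1)(n-2)|dw|^2\\
&+n(n-1)|p|^2-2(n-1)|dp+p\otimes dw|_1,\\
e^{-w}\cB(e^{-2w}g,e^wp)={}&\cB(g,p)-(n-1)\partial_{\mathbf n}w .
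\end{split}
\end{equation}
Here $\mathbf n$ is the outer unit normal of $\partial M$.

\begin{lemma}\label{lem:strict}
Let $M$ be connected. Suppose that $\cS\ge0$ and $\cB\ge0$, and that one of them is positive somewhere.
\begin{enumerate}
\item If $M$ is compact, a change \eqref{eq:conf} makes both positive everywhere.
\item If $M$ is noncompact without boundary and $K\subset M$ is compact, a change with $w$ compactly supported and $|dw|\le1$ keeps $\cS\ge0$ and makes $\cS>0$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $|dw|\le1$, the first expression in \eqref{eq:conf} is at least $\cS+2(n-1)\Delta w-C|dw|$ on a given compact set. Let $U$ be a small interior ball on whose closure $\cS>0$, or a small ball in $\partial M$ on whose closure $\cB>0$.

For (1), take a Morse function $b<0$ with $\partial_{\mathbf n}b>0$. If $U$ is interior, move the critical points into $U$ by an isotopy. Otherwise compose $b$ with an embedding $M\to M$ which misses the critical points and is the identity near $\partial M\setminus U$. Put $w=\varepsilon e^{\Lambda/b}$. For large $\Lambda$, we have $2(n-1)\Delta w-C|dw|>0$ off $U$ in the first case, and everywhere in the second. Also $\partial_{\mathbf n}w<0$ on $\partial M\setminus U$. Now take $\varepsilon$ small.

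For (2), choose a compact connected smooth domain containing $K\cup\overline U$ in its interior. Use the same $w$, with $b<0$ inside the domain and with $b=0$, $db\ne0$ on its boundary. Extend $w$ by zero.
\end{proof}

The next lemma trades the boundary inequality for a blow-up of $p$. Extend $\nu$ to a collar by parallel transport along normal geodesics.

\begin{lemma}\label{lem:collar}
Let $M$ be compact, with $\cS(g,p)>0$ and $\cB(g,p)>0$. Then there are a smooth function $w$ on $M$ and a smooth function $\rho\ge0$ on its interior, supported in the collar, such that $\rho\to\infty$ at $\partial M$, $|d\rho|=O(1+\rho^{3/2})$, and
\[
\inf\cS\big(e^{-2w}g,\ e^w(p+\rho\nu)\big)>0 .
\]
\end{lemma}

\begin{proof}
Let $t=-\operatorname{dist}(\cdot,\partial M)$. Choose $\ell,\sigma>0$ such that $\cS\ge\sigma$ on $M$ and
\[
\Delta t+(n-1)\langle p,\nu\rangle-|d\nu|_1\ge\sigma\qquad\text{on }\{t\ge-3\ell\}.
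\]
Let $\zeta(t)$ be nondecreasing, equal to $0$ near $-3\ell$ and to $1$ for $t\ge-2\ell$. Let $\xi(t)\ge0$ be smooth for $t<0$, equal to $0$ for $t\le-\ell/2$ and to $1/|t|$ near $0$. Put
\[
k=\zeta e^{\Lambda(t+\ell)},\qquad w=\int_{-3\ell}^tk,\qquad \eta=\xi^2,\qquad\rho=k+\eta .
\]
Then $k'\ge\Lambda k$ and $|\eta'|\le C(\xi+\xi^3)$, where $C$ denotes constants independent of $\Lambda$. For $p_1=p+\rho\nu$ we have
\[
dp_1+p_1\otimes dw=dp+\rho\,d\nu+\big((k'+k^2)\nu+kp\big)\otimes dt+(\eta'+k\eta)\,\nu\otimes dt .
\]
The inequality $|u+u'|\le|u|+\langle u,u'\rangle/|u|+|u'|^2/(2|u|)$ gives
\[
|(k'+k^2)\nu+kp|\le k'+k^2+k\langle p,\nu\rangle+Ck/\Lambda .
\]
When we insert these in \eqref{eq:conf}, the terms $k'$ and $k^2$ cancel. We are left with
\[
\frac{e^{-2w}\cS(e^{-2w}g,e^wp_1)-\cS(g,p)}{n-1}
\ge2k\Big(\sigma-\frac C\Lambda\Big)+(2k-C)\xi^2+2\xi^4-C(\xi+\xi^3).
\]
On the support of $\xi$ we have $k\ge e^{\Lambda\ell/2}$. So for large $\Lambda$ the right side is at least $-Ce^{-\Lambda\ell/2}$, which proves the lemma.
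\end{proof}

Positively curved backgrounds can be flattened without losing convexity.

\begin{lemma}\label{lem:flatten}
Let $\Omega$ be a compact smooth convex domain in a closed hemisphere of the unit sphere $(\sph^n,g)$, and let $\psi>0$ be smooth and convex on $\Omega$. Then $(\Omega,\psi^{-2}g)$ is isometric to $(\Omega_1,\psi_1^{-2}\eu)$, where $\Omega_1\subset\R^n$ is compact and convex and $D^2\psi_1>0$.
\end{lemma}

\begin{proof}
We first choose a minimum point $x_0$ of $\psi$ with $-x_0\notin\Omega$. If $\Omega$ contains no antipodal pair, any minimum will do. Otherwise $\Omega$ is a hemisphere, because its boundary is smooth. In that case $\psi$ is constant along the great circles of $\partial\Omega$, so by convexity it has an interior minimum.

Project stereographically from $-x_0$. Hemispheres containing $\Omega$ contain $x_0$, so they become balls or half-spaces. Hence the image $\Omega_1$ is convex. Here $g=\psi_0^{-2}\eu$ with $\psi_0=(1+|x|^2)/2$, and $\psi_1=\psi\psi_0$ satisfies
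\[
D^2\psi_1=\psi_0\Hess_g\psi+\big(\psi+\langle x,D\psi\rangle\big)\eu .
\]
This is positive definite, since $\psi$ is nondecreasing along geodesics from $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
Let $f\colon M\to(N,\widetilde g)$ be a comparison map. Since $\partial N$ is convex, the developing map identifies the universal cover of $(N,g)$ with a closed convex subset of $\R^n$ or of a sphere. In the second case we may replace $N$ by this finite cover, and $M$ by a component of the induced cover. If $N$ is then the whole sphere, $\psi$ is constant and Theorem \ref{thm:sphere} applies; its proof below does not use the present theorem. Otherwise Lemma \ref{lem:flatten} applies. So we may assume that $g$ is flat.

Take $V=f^*TN$, with the flat structure of $g$. Let $p=\nabla\psi\circ f$, and let $\nu$ be the pullback of the outer $g$-unit normal of $\partial N$. We have
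\[
\Sc_{\widetilde g}=2(n-1)\psi\Delta\psi-n(n-1)|\nabla\psi|^2,\qquad
H_{\widetilde g}=\psi H_g-(n-1)\partial_\nu\psi .
\]
As a map to $(N,g)$, $f$ satisfies $\|df\|\le\psi\circ f$. The Hessian of $\psi$ and the second fundamental form of $\partial N$ are nonnegative, so
\begin{equation}\label{eq:holder}
|dp|_1=|\Hess\psi\circ df|_1\le f^*(\psi\Delta\psi),\qquad |d\nu|_1\le f^*(\psi H_g).
\end{equation}
Therefore
\begin{equation}\label{eq:compare}
\cS(g_M,p)\ge\Sc_{g_M}-f^*\Sc_{\widetilde g}\ge0,\qquad
\cB(g_M,p)\ge H_{g_M}-f^*H_{\widetilde g}\ge0 .
\end{equation}
It suffices to show that $\cS$ and $\cB$ vanish identically. If they do not, Lemmas \ref{lem:strict} and \ref{lem:collar} give a metric $\widehat g$ on $M$ and a section $P_1$ over its interior with $\inf\cS(\widehat g,P_1)>0$. When $M$ is closed, only the first lemma is needed.

The universal cover of $N$ is convex and has a cocompact group of isometries. It is therefore of the form $\Omega\times\R^l$, where $\Omega\subset\R^{n-l}$ is a compact convex body, whose centroid we place at $0$. The bounded convex function $\psi$ is constant along $\R^l$. Let $(f_1,f_2)\colon\widetilde M\to\Omega\times\R^l$ be the lift of $f$ to the induced cover. There $p$, $\nu$ and $P_1$ take values in $\R^{n-l}$.

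Let $Y$ be the set of interior points of $\widetilde M$ with $|f_2|<2R$. On $Y$ put
\[
P_2=R^{-3/2}\theta(|f_2|/R)f_2,\qquad P=(P_1,P_2).
\]
Then $|dP_2|_1\le CR^{-3/2}\theta^{3/2}$, and $|P_2|^2\ge\theta^2/R$ wherever $\theta>1$. For large $R$ we conclude that
\[
\cS(\widehat g,P)\ge\cS(\widehat g,P_1)-CR^{-3/2}>0 .
\]
The map $P$ is proper and satisfies $|dP|=O(1+|P|^{3/2})$. Since $\langle\nu,f_1\rangle$ has a positive lower bound near $\partial\widetilde M$, we have $\langle P,(f_1,f_2)\rangle\to+\infty$ at infinity in $Y$. Hence $\deg P=\deg f\ne0$. So $P$ is a potential, contrary to Theorem \ref{thm:descent}.
\end{proof}

\section{Scalar-mean rigidity}\label{sec:rigid}

We use the equality case of \eqref{eq:holder}. Suppose that $B>0$, $\|L\|\le c$ and $|BL|_1=c\tr B$. Let $e_i$ be an orthonormal eigenbasis of $B$, with eigenvalues $b_i$. For some isometry $I$ we have $|BL|_1=\sum b_i\langle LIe_i,e_i\rangle$. So $LIe_i=ce_i$ for every $i$, and $L/c$ is an isometry.

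\begin{proof}[Proof of Theorem \ref{thm:rigid}]
As before, the case of the whole sphere follows from Theorem \ref{thm:sphere}. In the other cases, Lemma \ref{lem:flatten} lets us assume that $g$ is flat and $\Hess\psi>0$. We showed that $\cS(g_M,p)=0$, which forces equality in the first part of \eqref{eq:holder}. Hence $df$ is an isometry for $\widetilde g$ at every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Smoothness at infinity means that $\psi=|x|^2\psi_\infty(x/|x|^2)$ with $\psi_\infty$ smooth and positive near $0$. With $c=\psi_\infty(0)$, this gives
\[
\psi=c|x|^2+O(|x|),\qquad D\psi=2cx+O(1),\qquad \Delta\psi=2nc+O(|x|^{-1}).
\]
Let $f\colon M\to\sph^n$ be a comparison map. Choose a component $Y$ of $f^{-1}(\R^n)$ on which $f$ has nonzero degree. Then $p=D\psi\circ f\colon Y\to\R^n$ is proper and has nonzero degree, and $\cS(g_M,p)\ge0$ as in \eqref{eq:compare}.

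Suppose that $\cS>0$ somewhere on $Y$. The function
\[
J=(2n-1)|D\psi|^2-2\psi\Delta\psi-2|D\psi|=4(n-1)c^2|x|^2+O(|x|)
\]
is positive outside a closed ball. Let $K\subset Y$ be the preimage of this ball, and take $w$ from Lemma \ref{lem:strict}(2). Put $\eta=\varepsilon\sqrt\psi\circ f$, so that $|d\eta|\le\eta|p|/2$, and let $P=e^w(1+\eta)p$. By \eqref{eq:conf} and \eqref{eq:holder},
\[
\cS(e^{-2w}g_M,P)\ge\cS(e^{-2w}g_M,e^wp)+(n-1)e^{2w}\eta\,f^*J .
\]
For small $\varepsilon$ this is positive on all of $Y$. At infinity $|P|$ is comparable to $|f|^2$, while $|dP|=O(|f|^3)$. So $P$ is a potential, contrary to Theorem \ref{thm:descent}.

Thus $\cS=0$ on $Y$. By the equality case above, $f\colon Y\to(\R^n,\widetilde g)$ is a proper local isometry, and hence an isometry. Its inverse is distance non-increasing, so it extends to a continuous injection $\sph^n\to M$. By invariance of domain this is onto. So $Y$ is dense in $M$, and $f$ is an isometry.
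\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $\Omega\subset\R^n$ be a compact smooth convex domain, and let $\psi>0$ have positive definite Hessian. By Theorem \ref{thm:rigid}, $(\Omega,\psi^{-2}\eu)$ is fully scalar--mean rigid. This covers the metrics $(1+\sum a_ix_i^2)^{-2}\eu$, $a_i>0$, on the unit ball, which were introduced in \cite{WX} as rigid metrics that are not warped products.
\end{example}

\begin{example}
For $n\ge3$, the Schouten tensor of $\psi^{-2}\eu$ is
\[
\psi^{-1}D^2\psi-\tfrac12\psi^{-2}|D\psi|^2\eu .
\]
By Theorem \ref{thm:sphere}, every metric on $\sph^n$ which is conformal to the round one and has positive Schouten tensor is fully rigid. These metrics form a $C^2$-open subset of the conformal class. The round metric itself is the case treated in \cite{WWXZ}.
\end{example}

\begin{example}
The failure in Theorem \ref{thm:counter} occurs in every even dimension $n\ge4$. For $k\ge1$, the map $M\times\sph^{2k}\to N\times\sph^{2k}$ shows that the product of $g_N$ with a round metric is not fully extremal.

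This product is spin extremal. Given a spin comparison map $f$, twist the Dirac operator by the pullback of the graded spinor bundle of $\sph^{2k}$. Since $\Sc_{g_N}>0$, Llarull's estimate \cite{Ll} shows that the index vanishes. A further twist by $\mathcal O(1,1)$ changes the index by $\pm2\deg f$. Llarull's estimate and the estimate in Lemma \ref{lem:spin} then force equality of the scalar curvatures.
\end{example}

Our results do not decide the question of \cite{WX} for general backgrounds with nonnegative curvature operator. The descent in Section \ref{sec:descent} needs a potential with values in a flat bundle. The construction in Section \ref{sec:counter} uses a nearly Ricci-flat region with finite fundamental group. We therefore end with the following question.

\begin{question}
Is every compact manifold with nonnegative curvature operator, convex boundary and nonzero Euler characteristic fully scalar--mean extremal?
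\end{question}

\end{document}
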